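\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hst}{H^1_{st}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[A dichotomy for $\Z$-periodic translation surfaces]{Ergodic and non-ergodic $\Z$-periodic translation surfaces: a rationality dichotomy}
\author{Claude}
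\date{Autonomous unpublished manuscript}
\begin{abstract}
Fr\k{a}czek and Ulcigrai proved non-ergodicity, in almost every direction, for $\Z$-covers of translation surfaces whose defining class lies in a rational invariant plane with non-zero Lyapunov exponents. We show that rationality is also necessary, on every translation surface, and we bound the exceptional sets on both sides. If the plane is rational, the ergodic directions have Hausdorff dimension less than one. If it is not, the non-ergodic directions have Hausdorff dimension less than one. In particular, a connected recurrent $\Z$-cover of a surface of genus two is ergodic in almost every direction if and only if the surface does not cover a torus. The dimension bound also holds, uniformly in the parameters, for the ergodic directions of the periodic wind-tree model.
\end{abstract}
\maketitle

\section{Introduction and main results}

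On a compact translation surface the straight-line flow is ergodic in almost every direction. On a periodic surface of infinite area this can fail, even when the flow is recurrent. Fr\k{a}czek and Ulcigrai \cite{FU} gave a criterion for this failure. They applied it to periodic billiards and to all recurrent $\Z$-covers of square-tiled surfaces of genus two. In this paper we turn their criterion into a necessary and sufficient condition (Theorem~\ref{main}), with exceptional sets of dimension less than one. We state the applications first.

\subsection{$\Z$-covers in genus two and staircases}
Let $X=(M,\omega)$ be a compact connected translation surface. A class $\gamma\in H^1(M,\Z)$ defines an unramified $\Z$-cover $\widetilde X_\gamma$, in which the lift of a loop $\sigma$ moves by $\gamma(\sigma)$ sheets. (In \cite{FU} the Poincar\'e dual class is used.) The cover is connected if and only if $\gamma$ is primitive. Let $\Hst$ be the span of $[\Re\omega]$ and $[\Im\omega]$, and let $H^1_{(0)}$ be its orthogonal for the intersection form $\langle\cdot,\cdot\rangle$. Following \cite{HoW}, the cover is called \emph{recurrent} if $\gamma\in H^1_{(0)}$. We write $\mathcal E(X,\gamma)\subset S^1$ for the set of directions in which the flow on $\widetilde X_\gamma$ is ergodic for the area. We call $X$ a \emph{torus cover} if its absolute periods form a lattice in $\mathbb C$.

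\begin{theorem}\label{genustwo}
There is a constant $D<1$ with the following property. Let $X$ be any translation surface of genus two and let $\widetilde X_\gamma$ be any connected recurrent $\Z$-cover.
\begin{itemize}
\item[(1)] If $X$ is a torus cover, then $\dim_H\mathcal E(X,\gamma)\le D$.
\item[(2)] If $X$ is not a torus cover, then $\dim_H(S^1\setminus\mathcal E(X,\gamma))\le D$.
\end{itemize}
\end{theorem}

Torus covers are dense, and (2) makes no assumption on how well they approximate $X$. For an example, take $t>0$ and stack infinitely many $(2+t)\times1$ rectangles, each shifted by $1+t$ to the right of the one below. Identifying opposite boundary points horizontally and vertically gives a staircase $S_t$. The surface $S_1$ is the staircase $Z^\infty_{(3,0)}$ considered in \cite{FU}.

\begin{corollary}\label{stairs}
If $t$ is irrational, the flow on $S_t$ is ergodic in almost every direction. If $t$ is rational, it is non-ergodic in almost every direction. In both cases the exceptional directions have dimension at most $D$.
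\end{corollary}

\subsection{Periodic billiards}
Let $T(l)=(\R\times[0,1])\setminus(\Z\times[0,l])$ be the band with barriers. Let $E_2(a,b)$ be the wind-tree table, with an $a\times b$ obstacle at each point of $\Z^2$, and let $E_1(a,b)$ be its quotient by the vertical unit translation.

\begin{theorem}\label{billiards}
There is $D<1$ such that, for all $l,a,b\in(0,1)$, the directional billiard flows on $T(l)$, $E_1(a,b)$ and $E_2(a,b)$ are not ergodic and have no dense orbit, outside a set of directions of Hausdorff dimension at most $D$.
\end{theorem}

One cannot take $D=0$, since for rational $l$ the ergodic directions of $T(l)$ have positive dimension \cite{FU2}.

\subsection{The criterion}
Normalize $X$ to have area one. Its $SL(2,\R)$-orbit closure is an affine invariant submanifold $\cM$, which carries an ergodic affine probability measure $\nu$ \cite{EM,EMM}. By a \emph{hyperbolic plane bundle} over $\cM$ we mean a continuous $SL(2,\R)$-invariant subbundle $\cK\subset H^1_{(0)}$ whose fibres are symplectic planes and whose Lyapunov exponents $\pm\lambda$ for $\nu$ are non-zero. We do not assume that $\cK$ is locally constant.

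\begin{theorem}\label{main}
Let $\cK$ be a hyperbolic plane bundle over $\cM$. There is $D<1$ such that the following holds for every $X$ with orbit closure $\cM$ and every primitive $\gamma\in\cK(X)\cap H^1(M,\Z)$.
\begin{itemize}
\item[(1)] If $\cK(X)$ is defined over $\Q$, then $\dim_H\mathcal E(X,\gamma)\le D$.
\item[(2)] If $\cK(X)$ is not defined over $\Q$, then $\dim_H(S^1\setminus\mathcal E(X,\gamma))\le D$.
\end{itemize}
\end{theorem}

With measure zero in place of the dimension bound, part (1) is the criterion of \cite{FU}, extended to every surface by Fr\k{a}czek and Hubert \cite{FH} using \cite{CE}; see also \cite{Tu}. Our proof of (1) combines their mechanism with large deviations.

Part (2) is the main contribution. Ergodicity in almost every direction was proved by Hubert and Weiss for covers with a lattice Veech group and an infinite strip \cite{HW}, and by Fr\k{a}czek and Schmoll when the exponents vanish \cite{FS}. For generic cocycles and generic covers see \cite{CR,ABT,Gen}. In (2) the exponent is positive, the cover is unramified and the surface is prescribed.

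The constant $D$ is not explicit, and we do not determine the exact dimensions. We also do not treat classes $\gamma$ that lie in no invariant plane, which can occur in genus at least three.

\subsection{Outline and structure of the paper}
Sections \ref{KZ} and \ref{towers} contain preliminaries on the Kontsevich--Zorich cocycle and on towers. Part (1) is proved in Section~\ref{nonerg}.

For (2) we show that the displacement along a long orbit has a distribution on $\Z$ which is almost invariant under translation. As in Shmerkin's work on Bernoulli convolutions \cite{Sh}, we split it into a factor of nearly full dimension and a factor with Fourier decay. The first factor is handled in Section~\ref{collisions} by a projection argument in the manner of Kaufman \cite{Ka}. This is applied one range of scales at a time, as in \cite{HS}.

Fourier decay is reduced, as in \cite{BS}, to showing that the multiples of $\gamma$ are often far from the integer lattice. We prove this in Section~\ref{nonres}, which is where irrationality is used quantitatively. The argument draws on the exclusion method of Avila and Forni \cite{AF} (see also \cite{CF}), on the martingale method of \cite{CE}, and on the use of sublattices of every rank in \cite{EMMo}. Section~\ref{erg} proves (2), and Section~\ref{final} deduces the applications.

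\section{The Teichm\"uller flow and the Kontsevich--Zorich cocycle}\label{KZ}

Logarithms are in base $2$, $e(x)=\exp(2\pi ix)$, and $\|x\|_\T$ is the distance from $x$ to $\Z$. Put
\[
a^t=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},
\]
and let $P$ be the group they generate. We identify the cohomology groups along an $SL(2,\R)$-orbit and write $|\cdot|_Y$ for the Hodge norm at $Y$. By \cite{Fo}, $0<\lambda<1$ and
\begin{equation}\label{lip}
\|g\|^{-1}|v|_Y\le|v|_{gY}\le\|g\|\,|v|_Y\qquad(g\in SL(2,\R)).
\end{equation}

For $s\in[0,1]$ write $X_t=a^tu_sX$ and $|\cdot|_t=|\cdot|_{X_t}$. The vertical flow of $u_sX$ is, up to speed, the flow of $X$ in direction $(-s,1)$. Our hypotheses are invariant under rotations, so it suffices to study these vertical flows.

\begin{definition}
Fix $\cM$ and $\cK$. A property of $(X,\gamma,s)$ holds \emph{typically} if there are $D<1$ and a finite union $\cZ$ of proper affine invariant submanifolds of $\cM$ such that, for all $X\in\cM\setminus\cZ$ and $\gamma$ under consideration, it fails on a set of $s\in[0,1]$ of Hausdorff dimension at most $D$.
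\end{definition}

A finite conjunction of typical properties is typical. A surface with dense orbit never belongs to $\cZ$.

An invariant bundle is \emph{irreducible} if it has no proper non-zero $\nu$-measurable invariant subbundle. Let $V$ be the projection of the real tangent bundle of $\cM$ to absolute cohomology. It is flat, symplectic \cite{AEM}, and invariant under the Hodge star \cite{Fi}. We use the following results.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] \cite{EMM} If $Y$ has dense orbit in $\cM$ and $I$ is a bounded interval, the averages of $\delta_{a^tu_sY}$ over $(t,s)\in[0,T]\times I$ converge to $\nu$ as $T\to\infty$.
\item[(b)] \cite{BEW} If $W$ is an irreducible continuous subbundle of a tensor power of $H^1$, every $P$-invariant probability measure on $\mathbb P(W)$ projecting to $\nu$ is carried by the top Oseledets subspace.
\item[(c)] \cite{AAE} For $f\in C_c(\cM)$ and $\vep>0$, typically
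\[
\limsup_{T\to\infty}\Big|\frac1T\int_0^Tf(X_t)\,dt-\int f\,d\nu\Big|<\vep.
\]
\item[(d)] \cite{EFW} The algebraic hull of a flat subbundle of $H^1$ is the stabilizer of $\Hst$ in the Zariski closure of the monodromy. For a subbundle of $V^\perp$ it is the whole Zariski closure. On $V$ the Zariski closure is $Sp(V)$.
\end{itemize}
\end{theorem}

In \cite{AAE}, (c) is stated for rotations. The two versions are equivalent: $u_s$ is a lower triangular matrix $b$ times a rotation, and $a^tba^{-t}$ converges to a diagonal matrix. As usual, we pass to the normalization of $\cM$ and to a connected finite cover when this is needed to define the bundles. The lift of $\nu$ is ergodic, so it is the only $(a^t)$-invariant measure projecting to $\nu$. By compactness, (a) and (c) therefore hold on the cover.

Note that $\cK$ is irreducible. Indeed, a rotation conjugates $a^t$ to $a^{-t}$, so an invariant line bundle has exponent zero.

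\begin{lemma}\label{structure}
In case \textup{(2)} of Theorem~\ref{main}, $V=\Hst\oplus\cK$ and $V$ is defined over $\Q$. The bundles $\Hst$ and $\Hst\otimes\cK$ are irreducible.
\end{lemma}

\begin{proof}
Write $V=\Hst\oplus V_0$ with $V_0\subset H^1_{(0)}$. Each of the projections of $\cK$ to $V_0$ and to $V^\perp$ is either zero or almost everywhere injective.

Suppose that $\cK\subset V^\perp$. By (d) and continuity, $\cK(X)$ is monodromy invariant. The monodromy orbit of $\gamma$ then spans a rational flat subbundle of $\cK$, which equals $\cK$ by irreducibility. This is excluded. So $\cK$ injects into $V_0$. As $V_0$ is irreducible by (d), $\dim V_0=2$.

Suppose that $\cK$ also injects into $V^\perp$. Its image $W$ is a monodromy invariant plane. Since $Sp(4,\R)$ is almost simple and has larger dimension than $GL(2,\R)$, the Zariski closure of the monodromy on $V\oplus W$ contains $Sp(V)\times\{1\}$. The algebraic hull thus contains $Sp(V_0)\times\{1\}$, which does not preserve the graph $\cK$. Hence $\cK=V_0$.

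Finally, $V$ is spanned by the monodromy orbit of $\gamma$, and its algebraic hull is $SL(\Hst)\times SL(\cK)$. This gives the other assertions.
\end{proof}

\begin{lemma}\label{freq}
Let $q\ge1$ and $j\ge0$ be integers, and let $\cG\subset\cM$ be open with $\nu(\cG)>1-\vep$. Typically, the set of $n$ with $X_{qn+j}\notin\cG$ has upper density less than $\vep$.
\end{lemma}

\begin{proof}
For an $a^q$-invariant measure $m$ of mass at most one, put $\bar m=\int_0^1a^{q\tau}_*m\,d\tau$. If $\bar m=\nu$, then $m=\nu$, because $\nu$ is ergodic for $a^q$. By compactness, $m(\cG)>1-\vep$ whenever $\bar m$ lies in a suitable vague neighbourhood of $\nu$. By Theorem~\ref{known}(c), applied to finitely many functions, this typically holds for all vague limits $m$ of the empirical measures of $(X_{qn+j})_n$.
\end{proof}

In particular, the vertical flow of $u_sX$ is typically uniquely ergodic, by Masur's criterion \cite{Ma}. It has no saddle connection for all but countably many $s$. We assume both properties from now on.

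\subsubsection*{Growth of vectors}
Given an integer $\ell\ge1$, put $K=\ell+1$ and
\[
s_k=4^{-k\ell}\lfloor4^{k\ell}s\rfloor,\qquad Y_k=a^{k\ell}u_{s_k}X,\qquad\|\cdot\|_k=|\cdot|_{Y_k}.
\]
We call the index $k$ a \emph{step}. Give $[0,1]$ Lebesgue measure and let $\cF_k$ be the $\sigma$-algebra generated by $s_k$. Then $X_{k\ell}=u_\tau Y_k$, where $\tau$ is uniform on $[0,1]$ and independent of $\cF_k$. By \eqref{lip}, the norms $\|\cdot\|_k$ and $|\cdot|_{k\ell}$ on $H^1$ differ by a factor at most $2$. The norms $\|\cdot\|_k$ and $\|\cdot\|_{k+1}$ differ by a factor at most $2^K$.

Let $W$ be $\cK$ or, in the situation of Lemma~\ref{structure}, one of $\Hst$, $\Hst\otimes\cK$, $V$. Let $\chi(W)$ be $\lambda$, $1$, $1+\lambda$, $\lambda$, respectively. A \emph{test} of length $N$ in $W$ consists of a set $S\subset\{0,\dots,N-1\}$, independent of $s$, and of non-zero $\cF_k$-measurable vectors $w_k\in W$ for $k\in S$. Its \emph{gain} is
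\[
\sum_{k\in S}\Delta_k,\qquad\Delta_k=\log\frac{\|w_k\|_{k+1}}{\|w_k\|_k}.
\]

\begin{lemma}\label{tests}
Let $\delta>0$. There are $\ell\ge1/\delta$ and a relatively compact open set $\cU\subset\cM$ with the following property. Call a step $k$ \emph{expanding} if $X_{k\ell}\in\cU$. Suppose that for each $N$ we are given at most $C\exp(\delta^2N/64)$ tests of length $N$, where $C$ and the tests may depend on $X$ and $\gamma$. Then typically, for all large $N$, at most $\delta N$ steps $k\le N$ are not expanding, and each of these tests has gain at least
\[
\chi(W)K|S|-6\delta KN.
\]
If $W\neq V$, its gain is also at most $\chi(W)K|S|+6\delta KN$.
\end{lemma}

\begin{proof}
Let $W$ be irreducible and let $Y$ have dense orbit. We claim that
\[
\frac1\ell\int_{-\tau}^{1-\tau}\log\frac{|w|_{a^\ell u_sY}}{|w|_Y}\,ds\longrightarrow\chi(W)\qquad(\ell\to\infty),
\]
uniformly in $w\in W(Y)\setminus\{0\}$ and $\tau\in[0,1]$. Take any sequence of triples $(\ell,w,\tau)$ with $\ell\to\infty$ and $\tau$ convergent. Average the point masses at $a^tu_s(Y,[w])$ over $[0,\ell]\times[-\tau,1-\tau]$. Every limit of these averages is $P$-invariant, and it projects to $\nu$ by (a). By (b), it gives integral $\chi(W)$ to the bounded continuous function $\varphi(Y,[w])=\log(|w|_{aY}/|w|_Y)$. The claim follows.

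Hence, for large $\ell$, there is a relatively compact open $\cU$ with $\nu(\cU)>1-\delta$ such that at expanding steps
\[
|\mathbb E(\Delta_k\mid\cF_k)-\chi(W)K|\le\delta K.
\]
The lower bound also holds for $V$, since the norm of a vector is within a factor $\sqrt2$ of that of its larger component in $\Hst\oplus\cK$. At all steps $|\Delta_k|\le2K$, so the left side is at most $4K$. Lemma~\ref{freq} bounds the number of non-expanding steps.

By Azuma's inequality, the event
\[
\Big|\sum_{k\in S}\big(\Delta_k-\mathbb E(\Delta_k\mid\cF_k)\big)\Big|>\delta KN
\]
has probability at most $2\exp(-\delta^2N/32)$. The union of these events over the given tests has measure at most $2C\exp(-\delta^2N/64)$, and it is a union of intervals of length $4^{-\ell N}$. The points lying in infinitely many such unions form a set of dimension at most $1-\delta^2/(64\ell\ln4)$.
\end{proof}

Taking constant vectors, we find that for any $\vep>0$ and any given non-zero $v\in\cK(X)$, typically
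\begin{equation}\label{growth}
\limsup_{n\to\infty}\Big|\frac1n\log|v|_n-\lambda\Big|<\vep.
\end{equation}
Let $E^+(Y)\subset\cK(Y)$ be the unstable Oseledets line, and let $\hat\nu$ be the image of $\nu$ in $\mathbb P(\cK)$ under $Y\mapsto E^+(Y)$.

\begin{lemma}\label{freq2}
Let $\cG\subset\mathbb P(\cK)$ be open with $\hat\nu(\cG)>1-\vep$, and fix $q,j$. Typically, the set of $n$ with $(X_{qn+j},[\gamma])\notin\cG$ has upper density less than $\vep$.
\end{lemma}

\begin{proof}
An $(a^t)$-invariant lift of $\nu$ is carried by the two Oseledets lines. It therefore equals $\hat\nu$ if it gives integral $\lambda$ to $\varphi$. By compactness, an invariant measure is close to $\hat\nu$ if its projection is close to $\nu$ and its integral of $\varphi$ is close to $\lambda$. By Theorem~\ref{known}(c) and \eqref{growth}, this typically applies to all limits of the time averages along $(X_t,[\gamma])$. Now argue as in Lemma~\ref{freq}.
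\end{proof}

\section{$\Z$-covers and towers over interval exchanges}\label{towers}

We recall some standard facts on Rauzy--Veech induction and zippered rectangles; see \cite{Yo}. Let $Y$ have no vertical saddle connection, and fix a horizontal separatrix pointing to the right. An initial segment is \emph{admissible} if the vertical line through its right endpoint reaches a singularity, upwards or downwards, without meeting the segment again. Let $I_n$ be the longest admissible segment of length at most $2^{-n}$. We use it for all $n\in\Z$ if the separatrix is infinite, and for large $n$ otherwise. We call $n$ a \emph{level}. Level $n$ of $Y$ is level $0$ of $a^nY$.

The first return of the vertical flow to $I_n$ exchanges $d$ intervals $I_{n,\alpha}$, where $d$ depends only on the stratum. The surface is the union of $d$ rectangles based on these intervals, the \emph{towers} of level $n$. Let $\zeta_{n,\alpha}\in H_1(M,\Z)$ be the class of a return orbit from $I_{n,\alpha}$, closed up along $I_n$.

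Let $m<n$. The segment $I_m$ meets a tower $\beta$ of level $n$ in full horizontal segments, each contained in a single $I_{m,\alpha}$. We call such a segment a \emph{visit} of type $\alpha$; the base counts as a visit and the top does not. Its \emph{class} $\sigma\in H_1(M,\Z)$ is that of the loop which goes up from the base to the visit and returns along $I_m$. If $\beta$ has visits of type $\alpha$, let $\mu^{\alpha\beta}_{m,n}$ be the law of the class of a uniformly chosen one. For $v\in H^1(M,\R)$ put
\[
\Phi_{m,n}(v)=\max_{\alpha,\beta}\Big|\int e(v(\sigma))\,d\mu^{\alpha\beta}_{m,n}(\sigma)\Big|\le1.
\]
For $m<k<n$, the measure $\mu^{\alpha\beta}_{m,n}$ is a convex combination of the convolutions $\mu^{\alpha\alpha'}_{m,k}*\mu^{\alpha'\beta}_{k,n}$. Therefore
\begin{equation}\label{submult}
\Phi_{m,n}\le\Phi_{m,k}\Phi_{k,n}.
\end{equation}

\begin{lemma}\label{criterion}
Suppose that the vertical flow of $Y$ is ergodic. Let $p^{\alpha\beta}_{m,n}$ be the image of $\mu^{\alpha\beta}_{m,n}$ under $\gamma$. If for all large $m$
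\[
\inf_{n>m}\max_{\alpha,\beta}\sum_{k\in\Z}\big|p^{\alpha\beta}_{m,n}(k+1)-p^{\alpha\beta}_{m,n}(k)\big|=0,
\]
then the vertical flow of $\widetilde Y_\gamma$ is ergodic.
\end{lemma}

\begin{proof}
Fix a large $m_0$ and identify the preimage of $I_{m_0}$ with $I_{m_0}\times\Z$. Let $F$ be a bounded function invariant under the return map to this set. Let $F_m(\alpha,k)$ be its mean on $I_{m,\alpha}\times\{k\}$. Since $I_{m,\alpha}$ is the union of the visits of type $\alpha$, invariance gives
\[
F_m(\alpha,k)=\sum_\beta w_\beta\sum_jp^{\alpha\beta}_{m,n}(j)\,F_n(\beta,k-j)
\]
for a probability vector $(w_\beta)$ independent of $k$. Hence $F_m(\alpha,k+1)=F_m(\alpha,k)$.

The invariant function $F(x,k+1)-F(x,k)$ thus has mean zero on every lift of every visit of a tower of level $m$ to $I_{m_0}$. These visits form nested partitions whose mesh tends to zero, so the function vanishes. Then $F$ descends to $I_{m_0}$ and is constant.
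\end{proof}

Call $Y$ \emph{regular} if it has no horizontal or vertical saddle connection and no admissible length is a power of $2$. Since $\nu$ is invariant under rotations and under $a^t$, almost every $Y$ is regular. Near a regular surface, the visits and classes in any finite range of levels are constant, and lengths and heights vary continuously. When we define subsets of $\cM$ by properties of towers, we require the properties for all of the finitely many separatrices.

Call level $n$ \emph{$H$-balanced} if the heights of its towers lie between $2^n/H$ and $2^nH$, their widths exceed $2^{-n}/H$, and $|v(\zeta_{n,\alpha})|\le H|v|_{a^nY}$ for all $v$ and $\alpha$. Level $0$ is $H$-balanced on an open set whose measure tends to $1$ as $H\to\infty$. Let $n_0<\dots<n_k$ be $H$-balanced levels. A tower of level $n_{i+1}$ visits $I_{n_i}$ at most $H^22^{n_{i+1}-n_i}$ times. So the class of any visit of a tower of level $n_k$ to $I_{n_0}$ satisfies
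\begin{equation}\label{range}
|v(\sigma)|\le H^3\sum_{i<k}2^{n_{i+1}-n_i}|v|_{a^{n_i}Y}.
\end{equation}

\section{Non-ergodicity}\label{nonerg}

\begin{proposition}\label{propnonerg}
Let $\cK$ be a hyperbolic plane bundle over $\cM$. Consider the surfaces $X\in\cM$ for which $\cK(X)$ is rational, and the non-zero $\gamma\in\cK(X)\cap H^1(M,\Z)$. Typically, the vertical flow on the cover of $u_sX$ has two disjoint non-empty invariant open sets.
\end{proposition}

\begin{proof}
Let $\vep$ be small compared with $\lambda$. By Lemma~\ref{freq}, there are $H$ and a compact set such that, typically, the $H$-balanced levels $n_0<n_1<\cdots$ at which $X_{n_i}$ lies in this set satisfy $n_{i+1}-n_i\le2\vep n_i$ for large $i$.

Consider the identity map $(\cK(X),|\cdot|_0)\to(\cK(X),|\cdot|_n)$. By \eqref{growth}, applied to a basis, its norm is $2^{(\lambda+O(\vep))n}$. It preserves the intersection form, so its determinant is bounded above and below at the levels $n_i$. By \eqref{lip}, its smaller singular value is therefore $2^{(-\lambda+O(\vep))n}$ for all large $n$. The most contracted directions at $n$ and $n+1$ make an angle at most $2^{(-2\lambda+O(\vep))n}$. They converge to the direction of a vector $v\neq0$ with
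\[
|v|_n\le2^{(-\lambda+O(\vep))n}\quad\text{for large }n.
\]
By \eqref{growth}, $v$ is not a multiple of $\gamma$. As $\cK(X)$ is rational, we can scale $v$ so that $v=z-\xi\gamma$ with $z\in H^1(M,\Z)$. Here $\xi\notin\Z$, since non-zero integer classes have norm bounded below over a compact set.

An orbit segment from $I_{n_i}$ to itself lies in one tower of each sufficiently high level. Its class $\sigma$ is thus a difference of classes of two visits. For large $i$, \eqref{range} gives $|v(\sigma)|<\|\xi\|_\T$ for all such $\sigma$. Then $\|\xi\gamma(\sigma)\|_\T<\|\xi\|_\T$, so $\gamma(\sigma)\ne\pm1$. The orbits through the interiors of two consecutive lifts of $I_{n_i}$ form the required sets.
\end{proof}

\section{Collisions and cancellation}\label{collisions}

In Sections \ref{collisions}--\ref{erg} we assume the hypotheses of Theorem~\ref{main}(2). By Lemma~\ref{structure}, $\Lambda=V\cap H^1(M,\Z)$ is a lattice in the four-dimensional space $V=\Hst\oplus\cK$. Let $f=f(Y)$ be a unit vector of $E^+(Y)$.

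\begin{lemma}\label{coll}
Let $0<\kappa<1$ and $\vep>0$. As $T\to\infty$, the measure of the set of $Y$ such that
\[
(\mu^{\alpha\beta}_{-T,0}\times\mu^{\alpha\beta}_{-T,0})\{(\sigma,\sigma'):|f(\sigma-\sigma')|\le2^{-\kappa T}\}<2^{-(\kappa-\vep)T}\quad\text{for all }\alpha,\beta
\]
tends to $1$.
\end{lemma}

\begin{proof}
It suffices to work in a small neighbourhood of a regular surface, with a fixed separatrix and a fixed tower $\beta$ of level $0$. Use the period coordinates $x=[\Re\omega]$, $y=[\Im\omega]$, which lie in the real tangent space of $\cM$. The measure $\nu$ is smooth on the hypersurface $\langle x,y\rangle=1$. Two objects depend only on $y$.

The first is the sequence $\sigma_0,\sigma_1,\dots$ of classes of the successive crossings of $\beta$ by the separatrix. Indeed, the heights of the zippered rectangles and the gluing of their vertical sides are determined by $y$. The height of the $i$-th crossing is $y(\sigma_i)$.

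The second is the unstable plane $\R y\oplus E^+$ of $V$. Two nearby surfaces with the same $y$ are related by a piecewise affine map with derivatives $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. This map remains uniformly quasiconformal under $a^{-t}$, $t\ge0$. The Hodge norms along the two backward orbits are therefore comparable.

Choose measurably $f_0=f_0(y)$ in this plane, not parallel to $y$. Since $\langle x,f\rangle=0$, the vector $f$ is proportional to $f_0-cy$ with $c=\langle x,f_0\rangle$. For fixed $y$, this is a non-constant affine function of $x$, because $V$ is symplectic. So the law of $(y,c)$ is absolutely continuous with respect to the product of the law of $y$ and Lebesgue measure.

Take $H$ large and an integer $h$ with $2^h\ge4H^3$. The following hold outside a set whose measure tends to $0$ as $H\to\infty$, uniformly in $T$:
\begin{itemize}
\item $|c|\le H$ and $|f_0-cy|_Y\le H$;
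\item $\beta$ has width at least $1/H$, and every horizontal segment of length $H$ crosses it completely;
\item the levels $-T$ and $-T-h$ are $H$-balanced.
\end{itemize}
Here we used minimality of the horizontal flow and invariance of $\nu$. Under these conditions, the visits of $\beta$ to $I_{-T}$ have indices $i\le H2^T$, and at least $\lfloor2^T/H^2\rfloor$ of them have any given type. All crossings with $i\le H2^T$ lie in $I_{-T-h}$, so their heights are $2^{-T-h}/H$-separated.

Fix $y$ with this separation property. Let $Z(c)$ be the number of pairs $i,j\le H2^T$ with
\[
|f_0(\sigma_i-\sigma_j)-c\,y(\sigma_i-\sigma_j)|\le H2^{-\kappa T}.
\]
Then
\[
\int_{-H}^HZ(c)\,dc\le2H(H2^T+1)+\sum_{i\neq j}\frac{2H2^{-\kappa T}}{|y(\sigma_i-\sigma_j)|}\le C_HT\,2^{(2-\kappa)T}.
\]
So $Z(c)\le2^{(2-\kappa+\vep/2)T}$ outside a set of $c\in[-H,H]$ whose Lebesgue measure tends to $0$, uniformly in $y$. By absolute continuity, the corresponding $\nu$-measure tends to $0$. Dividing $Z(c)$ by $\lfloor2^T/H^2\rfloor^2$ gives the lemma.
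\end{proof}

\begin{lemma}\label{decay}
For every $\vep>0$ there are an integer $p\ge1$, a number $c>0$ and an open set $\mathcal D$ with $\nu(\mathcal D)>1-\vep$, on which
\[
\Phi_{0,p}(v)\le1-c\,\dist_Y(v,\Lambda)^2\qquad\text{for all }v\in V.
\]
\end{lemma}

\begin{proof}
Let $Y$ be regular. The finitely many classes of first return orbits to $I_{0,\alpha}$ generate $H_1(M,\Z)$, as they do for any horizontal segment. By minimality, for large $p$ each of them is a difference of classes of two visits of type $\alpha$, in every tower of level $p$. Evaluation on these classes is an injective homomorphism from $V/\Lambda$ to a torus. So one of them, say $\sigma-\sigma'$, satisfies
\[
\|v(\sigma-\sigma')\|_\T\ge c(Y)\dist_Y(v,\Lambda).
\]
Cancellation between the atoms $\sigma$ and $\sigma'$ gives the inequality, with a constant depending on $Y$ and $p$, on a neighbourhood of $Y$. Now choose $p$ large and then $c$ small.
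\end{proof}

\section{Non-resonance}\label{nonres}

Let $d_m(\xi)$ be the distance from $\xi\gamma$ to $\Lambda$ in the norm $|\cdot|_m$.

\begin{proposition}\label{propnonres}
There are $\eta_0,r_0>0$, depending only on $\cM$, such that typically the following holds for infinitely many $n$. For every real $\xi$ with $\|\xi\|_\T\ge2^{-\eta_0n}$, at least $\eta_0n$ integers $m\in[1,n]$ satisfy $d_m(\xi)\ge r_0$.
\end{proposition}

The plane $\cK(X)$ may be extremely well approximated by rational planes, so we first choose suitable scales. For $z\in V$ let $h_k(z)$ be the norm $\|\cdot\|_k$ of its $\Hst$-component. Write a bivector $w\in\bigwedge^2V$ as
\[
w=w_{st}\Omega_{st}+w^{mix}+w_\cK\Omega_\cK.
\]
Here $w^{mix}\in\Hst\otimes\cK$, and $\Omega_{st},\Omega_\cK$ are the bivectors of symplectic area one in the two planes. These have norm one at every step, since both planes are invariant under the Hodge star. Put $m_k(w)=\|w^{mix}\|_k$. The number $\iota(w)=w_{st}+w_\cK$ is an integer for $w\in\bigwedge^2\Lambda$.

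\begin{lemma}\label{scales}
There are $c=c(X,\gamma)>0$ and arbitrarily large $Q$ such that:
\begin{itemize}
\item[(a)] $h_0(z)\ge c/Q$ for all $z\in\Lambda\setminus\Z\gamma$ with $|\langle\gamma,z\rangle|\le Q$;
\item[(b)] $m_0(w)\ge c/Q$ for all non-zero $w\in\bigwedge^2\Lambda$ with $|w_{st}|<1$ and $|w_\cK|\le Q$.
\end{itemize}
\end{lemma}

\begin{proof}
In $V$ we have $\gamma^\perp=\Hst\oplus\R\gamma$. So $\Lambda\cap\gamma^\perp$ projects onto a lattice $\Lambda_0\subset\Hst$, with kernel $\Z\gamma$. Let $z_*$ generate $\Lambda$ modulo $\Lambda\cap\gamma^\perp$. Its $\Hst$-component is not in $\Q\Lambda_0$, since otherwise $\cK(X)$ would contain a rational vector independent of $\gamma$. One of its coordinates in a basis of $\Lambda_0$ is thus an irrational number $\vartheta$. If $Q+1$ is the denominator of a convergent of $\vartheta$, then $\|j\vartheta\|_\T\ge1/(2Q+2)$ for $0<|j|\le Q$. This proves (a).

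For (b), we may assume that $m_0(w)$ is less than a small constant. Contracting $w$ with $\langle\gamma,\cdot\rangle$ gives a vector of $\Lambda\cap\gamma^\perp$. It equals $-w_\cK\gamma$ plus a vector of $\Hst$ of norm $O(m_0(w))$. The latter lies in $\Lambda_0$, so it vanishes. Hence $w_\cK\in\Z$, and $w_{st}=\iota(w)-w_\cK=0$.

Now $\gamma\wedge w=\gamma\wedge w^{mix}$ is a small element of $\bigwedge^3\Lambda$, so it vanishes too. Thus $w=\gamma\wedge z$ with $z\in\Lambda\setminus\Z\gamma$. Since $w_\cK=\langle\gamma,z\rangle$ and $m_0(w)=\|\gamma\|_0h_0(z)$, (b) follows from (a) after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propnonres}]
Constants are chosen in this order: $\delta$ small in terms of $\lambda$; then $\ell$ and $\cU$ from Lemma~\ref{tests}; then $R$ large; then $\eta\le\delta$ small; then $\rho\le1$ small. None of them depends on $X$ or $\gamma$. The constants implicit in $O(\delta)$ depend only on $\lambda$. At expanding steps, the non-zero elements of $\Lambda$ and $\bigwedge^2\Lambda$ have norm at least some $\rho_0>0$ depending on $\cU$.

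For large $Q$ as in Lemma~\ref{scales}, let $k_*$ be the largest integer with $2^{Kk_*}\|\gamma\|_0\le Q$, and put $N=20k_*$. We keep one value of $Q$ for each $N$ that arises.

An \emph{$R$-family} is a collection of disjoint integer intervals in $[0,N]$, each of length at least $R$ and labelled by a positive integer at most four times its length. It has at most $N/R+1$ intervals. Counting endpoints and labels shows that there are at most $\exp(\delta^2N/200)$ such families, if $R$ and $N$ are large. We shall often use the \emph{covering lemma}: a finite collection of intervals has a disjoint subcollection covering at least half of its union.

The tests below are defined by rules that select vectors. Where a rule does not select a unique non-zero vector up to sign, we use a fixed non-zero vector instead. There will be at most $C\exp(\delta^2N/64)$ tests in all. We fix $s$ satisfying the conclusion of Lemma~\ref{tests} for them, and take $N$ large.

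\smallskip\noindent\emph{Step 1: bivectors.}
Let $q$ be an integer with $4R\le q\le k_*/2$. Call a non-zero $w\in\bigwedge^2\Lambda$ \emph{$q$-thin at $k$} if
\[
|w_\cK|\le2^{Kq},\qquad|w_{st}|\le2^{-2Kq},\qquad m_k(w)\le2^{-2Kq}.
\]
Call it \emph{very $q$-thin} if the last two bounds hold with $2^{-3Kq}$.

At an expanding step, two $q$-thin bivectors $w,w'$ are proportional. Indeed, $w''=\iota(w')w-\iota(w)w'$ has $\iota(w'')=0$, so $|w''_\cK|=|w''_{st}|$. Its norm is therefore at most $12\cdot2^{-Kq}<\rho_0$, and $w''=0$. For the same reason $\iota(w)\neq0$. This argument also applies at step $0$ once $q$ exceeds a constant depending on $X$.

Call a step \emph{clean} if it is expanding and has no very $q$-thin bivector for any $q$ in the above range. We claim that all but $O(\delta)N$ steps in $[(1-\lambda/4)k_*,N]$ are clean.

Let $k$ lie in this interval, and let $w$ be primitive and very $q$-thin at $k$. Let $i\ge0$ be minimal such that $w$ is $q$-thin throughout $[i,k]$.

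Suppose that $i=0$. Up to sign, $w$ is then one of at most $N+C_X$ bivectors that do not depend on $s$. Use the tests given by their mixed parts on initial intervals. By Lemma~\ref{scales}(b), the gain of $w^{mix}$ on $[0,k)$ is at most $\log(Q/c)\le Kk_*+C_{X,\gamma}$. By Lemma~\ref{tests}, it is at least
\[
(1+\lambda)Kk-6\delta KN\ge(1+\lambda/2-120\delta)Kk_*.
\]
This is impossible.

So $i>0$. Then $m_{i-1}(w)>2^{-2Kq}$, which gives $k-i\ge q/2-1$. By the covering lemma, the intervals $[i,k]$ whose first tenth contains no expanding step cover $O(\delta)N$ steps. For any other interval, choose an expanding $j$ in its first tenth. Then $k-j\ge q/4$ and
\[
\log\frac{m_k(w)}{m_j(w)}\le2K(j-i+1)-Kq\le K(k-j).
\]
Moreover, $\pm w$ is the only primitive $q$-thin bivector at $j$, and this description is $\cF_j$-measurable.

Each $R$-family thus defines a test in $\Hst\otimes\cK$: on an interval $[j,k)$ with label $q$, use the mixed part of that bivector. For a disjoint collection of the intervals just found, the gain is at most $K|S|$. Lemma~\ref{tests} gives $|S|\le6\delta N/\lambda$. The covering lemma now proves the claim.

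\smallskip\noindent\emph{Step 2: vectors.}
Put $A=\lceil4/\lambda\rceil$ and $q_*=\lambda k_*/(16A)$. Call a step $k$ \emph{Diophantine} if there is no integer $q\in[4R,q_*]$ and no non-zero $u\in\Lambda$ with
\begin{equation}\label{dioph}
\|u\|_k\le2^{Kq},\qquad h_k(u)\le2^{-24AKq}.
\end{equation}
We claim that all but $O(\delta)N$ steps in $[(1-\lambda/8)k_*,N]$ are Diophantine.

Let $k$ lie in this interval and let \eqref{dioph} hold with $u$ primitive. By Step 1 and the covering lemma, for all but $O(\delta)N$ such $k$ there is a clean step $j\in[k-2Aq,k-Aq]$. At that step
\[
\|u\|_j\le2^{3AKq},\qquad h_j(u)\le2^{-22AKq}.
\]
The exterior product of two independent lattice vectors with these bounds would be very $6Aq$-thin at $j$. So $\pm u$ is the only primitive vector with these bounds. Also, as $R$ is large,
\[
\log\frac{\|u\|_k}{\|u\|_j}\le Kq-\log\rho_0\le\frac\lambda2K(k-j).
\]
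As in Step 1, each $R$-family defines a test, now in $V$. A disjoint collection of these intervals $[j,k]$ has total length at most $12\delta N/\lambda$. This proves the claim.

\smallskip\noindent\emph{Step 3: coding the resonances.}
Call a step $k$ \emph{sound} if $\|u\|_k\ge\rho$ for all non-zero $u\in\Lambda$. By Lemma~\ref{freq} we may choose $\rho$ so that, typically, at most $\eta N/4$ steps in $[1,N]$ are not sound. Put $r=\rho2^{-K}/4$.

Let $\xi\in[0,1]$. Call $k\in[1,N]$ \emph{resonant} if it is sound and $\|\xi\gamma-z_k\|_k\le r$ for some $z_k\in\Lambda\setminus\Z\gamma$. The vector $z_k$ is unique, and $z_{k+1}=z_k$ when both steps are resonant. We shall prove:
\begin{equation}\label{claim}
\text{every $\xi\in[0,1]$ has more than $\eta N$ non-resonant steps.}
\end{equation}

Suppose that $\xi$ is a counterexample, with resonant steps $k_1<k_2<\cdots$. Its \emph{code} consists of this list and of the following ranks. We record the rank of $z_{k_1}$ when $\Lambda$ is ordered by $\|\cdot\|_0$. Whenever $g_i=k_{i+1}-k_i\ge2$, we record the rank of $z_{k_{i+1}}-z_{k_i}$ when $\Lambda$ is ordered by $\|\cdot\|_{k_i}$. Ties are broken by a fixed enumeration.

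The first rank is at most $C_{X,\gamma}2^{4Kk_1}$. The others are at most $2^{8Kg_i}$, since $k_i$ is sound and the vector has norm at most $\rho2^{Kg_i}$. We have $k_1\le\eta N+1$ and $\sum_{g_i\ge2}g_i\le2\eta N$. So all codes belong to a set, independent of $s$, of size at most
\[
C_{X,\gamma}\,2^{20K\eta N}\sum_{i\le\eta N}\binom Ni\le C_{X,\gamma}\exp(\delta^2N/200),
\]
for small $\eta$. A fixed code defines vectors $z_k$ for \emph{every} value of $s$, and $z_k$ is $\cF_k$-measurable. Tests indexed by a code and an $R$-family are therefore few enough for Lemma~\ref{tests}.

\smallskip\noindent\emph{Step 4: excluding the resonances.}
Put $\theta=\lambda/(400A)$. For a value $z$ of the sequence $(z_k)$, let $k^-$ and $k^+$ be the first and last resonant steps at which it is taken. Put $b=k^+-k^-$ and $q=\lfloor\theta b\rfloor$. Then $q\le q_*$.

The resonant steps form at most $\eta N+1$ runs, and $z_k$ is constant on each run. If $\eta$ is small in terms of $R$ and $\theta$, the intervals $[k^-,k^+]$ with $k^+\ge N/2$ and $q\ge4R$ therefore cover at least $N/4$ steps. By the covering lemma we can select values $z$ with these two properties whose intervals $[k^--b,k^+]$ are disjoint and satisfy
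\begin{equation}\label{total}
\sum b\ge N/20.
\end{equation}
We split the selected values into two kinds.

\emph{First kind: $h_{k^-}(z)\ge2^{-Kb/2}$.} Since $\gamma\in\cK$, we have $h_{k^+}(z)\le r\le1$. Use the test in $\Hst$ given on each $[k^-,k^+)$ by the $\Hst$-component of $z_{k^-}$. Its gain is at most $K|S|/2$. So these values contribute at most $12\delta N$ to \eqref{total}.

Every selected value with $k^-\le k_*$ is of the first kind. Indeed,
\[
|\langle\gamma,z\rangle|=|\langle\gamma,z-\xi\gamma\rangle|\le r\|\gamma\|_{k^-}\le Q.
\]
Lemma~\ref{scales}(a) then gives $h_{k^-}(z)\ge2^{-Kk_*}c/Q\ge2^{-3Kk_*}$, while $b\ge9k_*$.

\emph{Second kind: $h_{k^-}(z)<2^{-Kb/2}$.} Now $k^->k_*$, so $[k^--q,k^--q/2]$ lies in the range covered by Step 2. Discard $z$ if this interval has no step that is both resonant and Diophantine. The discarded values contribute $O(\delta)N$ to \eqref{total}. For each remaining value choose such a step $j$. Then
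\[
\|z-z_j\|_j\le r2^{Kq}+r\le\tfrac122^{Kq},\qquad h_j(z)\le2^{Kq-Kb/2}\le\tfrac122^{-24AKq}.
\]
Since $j$ is Diophantine, $z$ is the only lattice vector with these bounds. This description of $z$, in terms of the code and $(j,q)$, is $\cF_j$-measurable.

Consider the test in $V$ with $w_k=z-z_k$, where $S$ consists of the $k$ in the intervals $[j,k^-)$ for which $k$ and $k+1$ are both resonant. These vectors are non-zero by the definition of $k^-$. Hence
\[
\tfrac34\le\frac{\|z-\xi\gamma\|_k}{\|z-z_k\|_k}\le\tfrac54\qquad\text{at resonant steps }k\in[j,k^-).
\]
The quantity $\log\|z-\xi\gamma\|_k$ is smaller at $k^-$ than at $j$, and it changes by at most $K$ at each step. The step $k^--1$ is not resonant. So if $[j,k^-]$ contains $n'$ non-resonant steps, then $[j,k^-)$ contains at most $n'$ resonant runs, and at most $2n'$ transitions lie outside these runs. The gain on this interval is thus at most $(2K+1)n'$.

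The total gain is at most $3K\eta N$, and Lemma~\ref{tests} gives $|S|=O(\delta)N$. On the other hand,
\[
|S|\ge\sum(k^--j)-2\eta N,\qquad k^--j\ge q/2\ge\theta b/4.
\]
So the values of the second kind also contribute $O(\delta)N$ to \eqref{total}. For small $\delta$ this is a contradiction, and \eqref{claim} is proved.

\smallskip\noindent\emph{Conclusion.}
Put $n=\ell N$. By \eqref{growth}, typically $\|\gamma\|_k\ge2^{\lambda\eta n/8}$ for all $k\ge\eta N/4$. If $\|\xi\|_\T\ge2^{-\lambda\eta n/8}$, then at these steps $\xi\gamma$ is at distance at least $1$ from $\Z\gamma$. By \eqref{claim}, at least $\eta N/2$ of them are sound and non-resonant. Each such step has $d_{k\ell}(\xi)\ge r/2$. Take $r_0=r/2$ and $\eta_0=\min(\lambda\eta/8,\eta/(2\ell))$.
\end{proof}

\section{Ergodicity}\label{erg}

\begin{proposition}\label{properg}
In case \textup{(2)} of Theorem~\ref{main}, the vertical flow on the cover of $u_sX$ is typically ergodic.
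\end{proposition}

\begin{proof}
Take $\eta_0,r_0$ from Proposition~\ref{propnonres}. Take $p,c,\mathcal D$ from Lemma~\ref{decay}, with $\nu(\mathcal D)>1-\eta_0/10$ and $c\,4^{-p}r_0^2<1$. Fix an integer $J$ with $\lambda J<J-1$, and define $c_1>0$ by
\[
2^{-c_1}=(1-c\,4^{-p}r_0^2)^{\eta_0/(2pJ)}.
\]
Let $\vep$ be small compared with $\lambda$, $\eta_0$ and $c_1$. Let $L$ be a large multiple of $p$, and put $T=JL$.

Consider the following conditions on $(Y,[v])\in\mathbb P(\cK)$, where $|v|_Y=1$:
\begin{itemize}
\item[(G1)] $|v|_{a^{-T}Y}<2^{-(\lambda-\vep)T}$;
\item[(G2)] $|v(\sigma)|<2^{\vep T}$ for all visits of the towers of level $0$ to $I_{-T+L}$;
\item[(G3)] for all $\alpha,\beta$, two independent samples $\sigma,\sigma'$ of $\mu^{\alpha\beta}_{-T+L,0}$ satisfy $|v(\sigma-\sigma')|\le2^{-(\lambda-3\vep)T}$ with probability less than $2^{-(\lambda-4\vep)T}$.
\end{itemize}
Each has $\hat\nu$-measure tending to $1$ as $L\to\infty$. For (G1) this is Oseledets' theorem. For (G2), let $Y$ be generic and $v=f(Y)$. By Birkhoff's theorem the gaps between $H$-balanced levels near $-n$ are $o(n)$, for $H$ large, while $|v|_{a^{-n}Y}$ decays exponentially. So \eqref{range} bounds $v(\sigma)$ independently of $L$. For (G3), apply Lemma~\ref{coll} with $T-L$ in place of $T$ and $\kappa=(\lambda-3\vep)J/(J-1)<1$.

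The conditions are open at regular surfaces. We can therefore fix $L$, with $2^{\vep T}\ge4d^2$, so that they hold on an open set $\cG$ with $\hat\nu(\cG)>1-\vep^2$.

By Section~\ref{KZ} and Proposition~\ref{propnonres}, the following typically hold, for a suitable $H$:
\begin{itemize}
\item the conclusion of Proposition~\ref{propnonres}, and \eqref{growth} for $\gamma$;
\item the levels that are not $H$-balanced have upper density less than $\vep$;
\item the set of $j$ with $X_{pj}\notin\mathcal D$ has upper density less than $\eta_0/10$;
\item for each $0\le i<J$, the set of $t$ with $(X_{iL+tT},[\gamma])\notin\cG$ has upper density less than $\vep^2$.
\end{itemize}
Fix such an $s$ and a level $m$. Let $N$ be a large integer given by Proposition~\ref{propnonres}. Let $N'\ge(1-\vep)N$ be the last $H$-balanced level not exceeding $N$. We verify the hypothesis of Lemma~\ref{criterion} along these $N'$.

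\smallskip\noindent\emph{The support.}
The gaps between $H$-balanced levels up to $N'$ are at most $\vep N+1$. The levels from $m$ to the next $H$-balanced level contribute a bounded amount. By \eqref{range} and \eqref{growth}, each $p^{\alpha\beta}_{m,N'}$ is supported in
\begin{equation}\label{support}
[-2^{(\lambda+3\vep)N},2^{(\lambda+3\vep)N}].
\end{equation}

\smallskip\noindent\emph{The $L^2$ estimate.}
Fix $0\le i<J$ and put $n_t=iL+tT$. Split $[n_{t-1},n_t]$ into the \emph{block} $[n_{t-1},n_{t-1}+L]$ and the \emph{window} $[n_{t-1}+L,n_t]$, both said to be of class $i$. Call $t$ \emph{good} if $(X_{n_t},[\gamma])\in\cG$.

Put $x_t=\log|\gamma|_{n_t}-t$, and call $t$ a \emph{record} if $x_t\ge x_{t'}$ for all $0\le t'\le t$. We have $x_t-x_{t-1}\ge\lambda T/2$ for good $t$, and $x_t-x_{t-1}\ge-2T$ always. The increments over a maximal run of non-records have negative sum. So, up to any index, the number of non-records is at most $1+4/\lambda$ times the number of indices that are not good.

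Let $\mathcal T_i$ be the set of good $t$ such that $t-1$ is a record and the window lies in $[m,N']$. For small $\vep$ and large $N$, we get $|\mathcal T_i|\ge(1-2\vep)N/T$. Put
\[
\Psi_i(\xi)=\prod_{t\in\mathcal T_i}\Phi_{n_{t-1}+L,n_t}(\xi\gamma).
\]
We claim that
\begin{equation}\label{L2}
\int_0^1\Psi_i(\xi)^2\,d\xi\le2^{-(\lambda-7\vep)N}.
\end{equation}

Bound the square of each maximum by the sum of squares over $(\alpha,\beta)$, and expand the product. The integral is then at most a sum of $d^{2|\mathcal T_i|}$ probabilities $\mathbb P(\sum_tZ_t=0)$. Here the $Z_t$ are independent, and $Z_t=\gamma(\sigma-\sigma')$ for two independent samples of one of the measures of the $t$-th window. By (G2), the record property and (G1),
\[
\sum_{t'<t}|Z_{t'}|\le4\cdot2^{\vep T}|\gamma|_{n_{t-1}}\le\varrho_t,\qquad\varrho_t:=2^{-(\lambda-3\vep)T}|\gamma|_{n_t}.
\]
So on the event $\sum Z_t=0$, each $Z_t$ lies within $\varrho_t$ of a number determined by the $Z_{t'}$ with $t'>t$.

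For a difference $Z$ of two independent copies of a real random variable,
\[
\sup_y\mathbb P(|Z-y|\le\varrho)\le4\,\mathbb P(|Z|\le\varrho).
\]
This follows by partitioning $\R$ into intervals of length $\varrho$ and using the Cauchy--Schwarz inequality. Conditioning from the top window downwards and using (G3), we bound the integral by
\[
\big(4d^22^{-(\lambda-4\vep)T}\big)^{|\mathcal T_i|}\le2^{-(\lambda-5\vep)(1-2\vep)N}.
\]
This proves \eqref{L2}.

\smallskip\noindent\emph{Fourier decay.}
Let $\|\xi\|_\T\ge2^{-\eta_0N}$. By Proposition~\ref{propnonres} and \eqref{lip}, at least $\eta_0N/p$ multiples $n$ of $p$ in $[0,N]$ have $d_n(\xi)\ge2^{-p}r_0$. At least $\eta_0N/(2p)$ of them also satisfy $X_n\in\mathcal D$ and $[n,n+p]\subset[m,N']$. Each interval $[n,n+p]$ lies in a block of some class. So for some $i$, at least $\eta_0N/(2pJ)$ of them lie in blocks of class $i$. These do not overlap the windows of class $i$. By \eqref{submult} and Lemma~\ref{decay},
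\[
\Phi_{m,N'}(\xi\gamma)\le2^{-c_1N}\Psi_i(\xi).
\]
For the remaining $\xi$ we use $|1-e(\xi)|\le2\pi2^{-\eta_0N}$ and $\Phi_{m,N'}(\xi\gamma)\le\Psi_0(\xi)$.

\smallskip
Let $p_*$ be any of the measures $p^{\alpha\beta}_{m,N'}$. The Cauchy--Schwarz inequality, Parseval's identity, \eqref{support} and \eqref{L2} give
\begin{align*}
\Big(\sum_k|p_*(k+1)-p_*(k)|\Big)^2&\le4\cdot2^{(\lambda+3\vep)N}\int_0^1|1-e(\xi)|^2\,\Phi_{m,N'}(\xi\gamma)^2\,d\xi\\
&\le CJ\,2^{10\vep N}\big(2^{-2\eta_0N}+2^{-2c_1N}\big).
\end{align*}
The constants $\eta_0$ and $c_1$ were fixed before $\vep$, so the right side tends to $0$. Lemma~\ref{criterion} completes the proof.
\end{proof}

\section{Final arguments}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
A surface with dense orbit avoids every exceptional union $\cZ$. Apply Propositions \ref{propnonerg} and \ref{properg} to finitely many rotations of $X$.
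\end{proof}

\begin{proof}[Proof of Theorem \ref{genustwo}]
In genus two, $\cK=H^1_{(0)}$ has non-zero exponents for every affine measure \cite{Ba}. The plane $\cK(X)$ is rational if and only if $\Hst(X)$ is rational, that is, if and only if $X$ is a torus cover.

For (1), apply Proposition~\ref{propnonerg} to each of the two strata. Then apply it to the finitely many submanifolds forming $\cZ$, and continue. The dimension drops at each stage, so the process stops. It yields one constant $D<1$ for all torus covers.

For (2), Lemma~\ref{structure} shows that the orbit closure of $X$ has $V=H^1$. By McMullen's classification \cite{McM}, it is a whole stratum. So Theorem~\ref{main}(2) applies, with only two possible values of $\cM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stairs}]
The quotient of $S_t$ by its period is a $(2+t)\times1$ rectangle with its vertical sides identified. Its top is divided into segments $s_1,s_2,s_3$ of lengths $1,t,1$, which are glued to the bottom in reverse order. This surface has genus two and a single singularity. The three segments and the vertical side form a basis of its homology. The cover is dual to $\pm(s_3-s_1)$, which is primitive and has zero holonomy. The periods are generated by $1$, $t$ and $i$, so they form a lattice if and only if $t\in\Q$.
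\end{proof}

\begin{proof}[Proof of Theorem \ref{billiards}]
We use the unfoldings described in \cite[\S8]{FU}. For every $l$, the table $T(l)$ unfolds to a recurrent $\Z$-cover of a genus two double cover of a torus. The proof of Theorem~\ref{genustwo}(1) applies to it.

The tables $E_1(a,b)$ unfold to $\Z$-covers of surfaces in a single affine invariant locus of four-fold covers of $\mathcal H(2)$. The defining class lies in a rational invariant plane, an eigenspace of the deck group. This plane has non-zero exponents for every affine measure on the locus \cite{DHL}. Proposition~\ref{propnonerg} and the same induction on the dimension give a constant $D<1$ independent of $(a,b)$.

In each case the billiard flow has two disjoint non-empty invariant open sets, so it is not ergodic and has no dense orbit. These sets lift from $E_1(a,b)$ to $E_2(a,b)$.
\end{proof}

\end{document}
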